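\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}_\ell}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}

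\title[The Module Koszulity Conjecture fails for function fields]{Positselski's Module Koszulity Conjecture fails for function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12G05; Secondary 16S37, 19D45, 20J06}
\keywords{Maximal pro-$\ell$ Galois groups, Bogomolov's Conjecture, Koszul modules, Milnor $K$-theory, formality}

\begin{document}

\begin{abstract}
For a prime number $\ell$, L.~Positselski conjectured that the ideal of Steinberg relations in the exterior algebra of $\K^\times/(\K^\times)^\ell$ has a linear free resolution for every field $\K$ with enough roots of unity. He showed that this would imply Bogomolov's freeness conjecture.
We prove that his conjecture is false for every $\ell$. It fails for every such field which is finitely generated of transcendence degree at least $2$ over a subfield, e.g., for $\C(x,y)$, and for the fixed fields of the pro-$\ell$ Sylow subgroups of their absolute Galois groups (cf.\ Theorem~\ref{thm:one}). The non-linear syzygies are explicit, and they are detected by a reciprocity law built from the Moore determinant.
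We also show that some of these syzygies are cancelled by higher differentials. It follows that the $\F_\ell$-cochain algebra of a function field of transcendence degree at least $2$ over an algebraically closed field is never formal (cf.\ Theorem~\ref{thm:three}).
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Fix a prime number $\ell$. We call a field $\K$ {\sl admissible} if it contains a primitive $\ell^{\mathrm{th}}$-root of unity, and a square root of $-1$ in case $\ell=2$. In particular $\chr(\K)\neq\ell$. For such a field put
\[
V=\K^\times/(\K^\times)^\ell,\qquad \Lambda=\textstyle\bigwedge^\bullet V,\qquad H=K^M_\bullet(\K)/\ell=\Lambda/J,
\]
where $J$ is the ideal generated by the Steinberg relations $t\wedge(1-t)$. By the Norm Residue Theorem (cf.\ \cite{HW}), $H$ is the $\F_\ell$-cohomology algebra both of the absolute Galois group $G_\K$ and of its maximal pro-$\ell$ quotient $G_\K(\ell)$.

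Let $\sqrt[\ell^\infty]{\K}$ be the field generated by all roots of $\ell$-power order of all elements of $\K$. The following is L.~Positselski's version of a conjecture of F.~Bogomolov (cf.\ \cite{Bog}, \cite[Conjecture~2]{P1}). In the terminology of C.~Quadrelli and Th.~Weigel \cite{QW}, it says that $G_\K(\ell)$, with its cyclotomic orientation, has the {\sl Bogomolov-Positselski property}.

\begin{conj}\label{conj:BP}
For every admissible field $\K$, the maximal pro-$\ell$ Galois group of $\sqrt[\ell^\infty]{\K}$ is a free pro-$\ell$ group.
\end{conj}

Positselski proposed to deduce this from a statement on the syzygies of $J$. Set
\begin{equation}\label{eq:T}
T^n_d(\K)=\Tor^\Lambda_{d,\,d+n}(\F_\ell,H),
\end{equation}
where $d$ is the homological degree and $d+n$ the internal degree. For $d\geq1$ this space is isomorphic to $\Tor^\Lambda_{d-1,\,d+n}(\F_\ell,J)$. The next statement is his {\sl Module Koszulity Conjecture~1} (cf.\ \cite[Theorem~2]{P1} and the introduction of \cite{P2}).

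\begin{conj}\label{conj:MK}
For every admissible field $\K$, the $\Lambda$-module $J$ has a linear free resolution, i.e., $T^n_d(\K)=0$ for all $n\geq2$ and $d\geq0$.
\end{conj}

By \cite{P1}, Conjecture~\ref{conj:MK} implies both Conjecture~\ref{conj:BP} and the Koszulity of the algebra $H$. It was proved in \cite{P2} for local and global fields. Quadrelli and Weigel characterized the Bogomolov-Positselski property by the injectivity of a transgression map, and asked how their criterion is related to the spaces \eqref{eq:T} (cf.\ \cite[Theorem~1.4 and Remark~1.5]{QW}). J.~Feuerpfeil answered this question, and he showed that Efrat's Elementary Type Conjecture implies Conjecture~\ref{conj:MK} when $V$ is finite (cf.\ \cite{Feu}). These results do not cover function fields of surfaces, which are the first open case in Bogomolov's original setting.

Our first purpose is to show that Conjecture~\ref{conj:MK} is false there. We say that an algebraic extension has {\sl degree prime to $\ell$} if all its finite subextensions do.

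\begin{thm}\label{thm:one}
Let $\K_0$ be a field which is finitely generated of transcendence degree at least $2$ over a subfield. Let $\K$ be an admissible algebraic extension of $\K_0$ of degree prime to $\ell$. Then
\[
T^2_d(\K)\neq0\qquad\text{for every }d\geq\ell^2+\ell-2.
\]
\end{thm}

One may take $\K=\K_0$ if $\K_0$ is admissible. One may also take the fixed field of a pro-$\ell$ Sylow subgroup of $G_{\K_0}$, so the conjecture cannot be saved by restricting it to fields whose absolute Galois group is pro-$\ell$. For $\K=\C(x,y)$ a non-trivial class is represented by the cycle
\begin{equation}\label{eq:explicit}
\{1-x,1-y\}\otimes x^{(\ell-1)}y^{(\ell^2-1)}
\end{equation}
of the Koszul complex (cf.\ \S~\ref{ss:koszul}). For $\ell=2$ and $H^3=0$ the bound on $d$ is sharp (cf.\ Proposition~\ref{prop:sharp}).

In transcendence degree $m$ over an algebraically closed field one has $H^n=0$ for $n>m$. This gives the following.

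\begin{cor}\label{cor:class}
A finitely generated extension of an algebraically closed field of characteristic not $\ell$ satisfies Conjecture~\ref{conj:MK} if, and only if, its transcendence degree is at most $1$.
\end{cor}

In fact, the resolution of $J$ is as far from linear as the cohomological dimension allows.

\begin{thm}\label{thm:two}
Let $\K_0$ be finitely generated of transcendence degree $m$ over a field $k$ which is algebraically closed or of characteristic $0$. Let $\K$ be an admissible algebraic extension of $\K_0$ of degree prime to $\ell$. Then
\[
T^n_d(\K)\neq0\qquad\text{whenever }1\leq n\leq m\text{ and }d\geq \ell+\ell^2+\cdots+\ell^n-n.
\]
\end{thm}

The implication from Conjecture~\ref{conj:MK} to Conjecture~\ref{conj:BP} can be read off a spectral sequence. Its second page is $T^\bullet_\bullet(\K)$, and it converges to the cohomology of the group in Conjecture~\ref{conj:BP} (cf.\ \S~\ref{ss:ss}). Our second purpose is to show that classes like \eqref{eq:explicit} can be killed on a later page.

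\begin{thm}\label{thm:three}
Let $\K_0$ be finitely generated of transcendence degree at least $2$ over an algebraically closed field of characteristic not $\ell$. Let $\K$ be an algebraic extension of $\K_0$ of degree prime to $\ell$. Then
\begin{itemize}
\item[(a)] the spectral sequence \eqref{eq:ss} does not degenerate at its second page;
\item[(b)] the differential graded $\F_\ell$-algebra of continuous cochains $C^\bullet(G_\K,\F_\ell)$ is not formal.
\end{itemize}
\end{thm}

Positselski found non-formal local fields, and asked whether non-formality can occur in the presence of all roots of unity of $\ell$-power order (cf.\ \cite{P3}). A.~Merkurjev and F.~Scavia showed that it can, using the function field of a Severi-Brauer variety over a rational function field in two variables (cf.\ \cite{MS}; see \cite{PQ} for recent results on formality of pro-$\ell$ groups). By Theorem~\ref{thm:three} it already occurs for $\C(x,y)$, which has cohomological dimension $2$.

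\begin{rem}
We neither prove nor disprove Conjecture~\ref{conj:BP}. Our results also leave open the Koszulity of the algebra $H$, and the Module Koszulity Conjecture~2 of \cite{P2} on principal ideals of $H$. They show that, for function fields, Conjecture~\ref{conj:BP} can only hold through the action of higher differentials.
\end{rem}

\section{The Koszul complex of a field}
\label{sec:koszul}

\subsection{Divided powers}
\label{ss:div}
For an $\F_\ell$-vector space $W$, let $\Gamma^\bullet W$ be its divided power algebra, and let $v^{(a)}$ be the $a$-th divided power of $v\in W$. Suppose that $W$ has a finite basis $v_1,\ldots,v_m$ with dual basis $x_1,\ldots,x_m$, and put
\[
S=\operatorname{Sym}^\bullet(W^\vee)=\F_\ell[x_1,\ldots,x_m],\qquad \bx=\sum_i v_i\otimes x_i\in W\otimes S.
\]
Then $\Gamma^dW$ is dual to $S^d$, and the monomials $\prod v_i^{(a_i)}$ are dual to the monomials $\prod x_i^{a_i}$.

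Given $t=(t_1,\ldots,t_n)\in W^n$, we write $Q\mapsto Q|_t$ for the homomorphism $S\to\F_\ell[y_1,\ldots,y_n]$ which sends $x\in W^\vee$ to $\sum_j x(t_j)y_j$. The value of $Q$ on $\prod t_j^{(a_j)}$ is the coefficient of $\prod y_j^{a_j}$ in $Q|_t$.

\subsection{Cycles and boundaries}
\label{ss:koszul}
Let $\K$ be admissible. The Cartan complex $\Lambda\otimes\Gamma^\bullet V$ is a free resolution of the trivial $\Lambda$-module $\F_\ell$. Hence $T^n_d(\K)$ is the cohomology in the middle of the {\sl Koszul complex}
\begin{equation}\label{eq:koszul}
H^{n-1}\otimes\Gamma^{d+1}V\overset{\partial}{\longrightarrow}H^n\otimes\Gamma^dV\overset{\partial}{\longrightarrow}H^{n+1}\otimes\Gamma^{d-1}V.
\end{equation}
Here $\partial(h\otimes\prod_j v_j^{(a_j)})=\sum_i v_ih\otimes v_i^{(a_i-1)}\prod_{j\neq i}v_j^{(a_j)}$, with $v^{(-1)}=0$. This complex is functorial in $\K$ and commutes with directed unions of fields.

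Let $W\subseteq V$ be finite-dimensional. A linear map $\omega\colon H^n\to S^d$ defines a linear form $\hat\omega$ on $H^n\otimes\Gamma^dW$. We extend $\omega$ to $H^n\otimes S$ by $S$-linearity. Lowering the exponent of $v_i$ is dual to multiplying by $x_i$, so one has the following.

\begin{fact}\label{fact:dual}
For $h\in H^{n-1}$, the form $\hat\omega$ vanishes on $\partial(h\otimes\Gamma^{d+1}W)$ if, and only if, $\omega(\bx h)=0$.
\end{fact}

\begin{exam}\label{ex:cycle}
Let $t=(t_1,\ldots,t_n)$ with $t_j\in\K\smallsetminus\{0,1\}$, and put $\beta_t=\{1-t_1,\ldots,1-t_n\}\in H^n$. The Steinberg relations give $t_j\beta_t=0$ for all $j$. Therefore
\[
\bc_t(a_1,\ldots,a_n)=\beta_t\otimes t_1^{(a_1)}\cdots t_n^{(a_n)}
\]
is a cycle of \eqref{eq:koszul} for all $a_1,\ldots,a_n\geq0$.
\end{exam}

\section{A reciprocity law for the Moore determinant}
\label{sec:rec}

\subsection{The Moore determinant}
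\label{ss:moore}
Fix $n\geq1$, and consider the polynomials over $\F_\ell$
\[
P(z_1,\ldots,z_n)=\det\bigl(z_i^{\ell^j-1}\bigr)_{1\leq i,j\leq n},\qquad M=z_1\cdots z_n\,P=\det\bigl(z_i^{\ell^j}\bigr)_{1\leq i,j\leq n}.
\]
Thus $M$ is the $\ell$-th power of Moore's determinant \cite{Moo}. The polynomial $P$ is alternating and homogeneous of degree
\[
d_n=\ell+\ell^2+\cdots+\ell^n-n.
\]
It contains the monomial $z_1^{\ell-1}z_2^{\ell^2-1}\cdots z_n^{\ell^n-1}$ with coefficient $1$.

\begin{fact}\label{fact:moore}
\begin{itemize}
\item[(a)] Let $z_1,\ldots,z_{n-1}$ lie in a commutative $\F_\ell$-algebra. The map $z\mapsto z\,P(z_1,\ldots,z_{n-1},z)$ is $\F_\ell$-linear, and it vanishes at $z_1,\ldots,z_{n-1}$.
\item[(b)] Let $A$ be an $n\times n$ matrix over $\F_\ell$, and let $y$ be the column of the variables $y_1,\ldots,y_n$. If $\det A=0$, then $P(Ay)=0$. Otherwise
\[
P(Ay)=\frac{\det A\cdot M(y)}{\prod_i(Ay)_i}.
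\]
\end{itemize}
\end{fact}

\begin{proof}
(a) Multiplication by $z$ turns the last row of the determinant into $(z^\ell,\ldots,z^{\ell^n})$, which is $\F_\ell$-linear in $z$. If $z=z_i$, then two rows of the determinant defining $P$ agree.

(b) If $A$ has a zero row, then so does the determinant $P(Ay)$. If not, divide the identity $M(Ay)=\det A\cdot M(y)$ by the non-zero polynomial $\prod_i(Ay)_i$.
\end{proof}

\subsection{The reciprocity law}
\label{ss:rec}
For the rest of this section we fix the following data.
\begin{itemize}
\item[(i)] An integral regular projective scheme $Y$ of dimension $n$ over a field $k$, with admissible function field. The spaces $V$ and $H$ refer to $k(Y)$.
\item[(ii)] A strict normal crossings divisor $D$ on $Y$, with irreducible components $D_\alpha$ indexed by a totally ordered set $I$. A {\sl $D$-unit} is a function in $k(Y)^\times$ which is invertible outside $D$.
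\item[(iii)] A subspace $W\subseteq V$ spanned by finitely many $D$-units.
\item[(iv)] An integer $e\geq0$ such that $\ell^e$ divides the degree over $k$ of every closed point of $Y$.
\end{itemize}

The intersection number $(F_1\cdots F_n)$ of $n$ divisors on $Y$ is the degree of a zero-cycle, so it is divisible by $\ell^e$. Put
\[
[F_1\cdots F_n]=\ell^{-e}(F_1\cdots F_n)\bmod\ell .
\]
This symbol is symmetric and multilinear, and it depends only on linear equivalence classes (cf.\ \cite[Ch.~2]{Ful}). For $\sigma\subseteq I$ we write $D_\sigma$ for the product of the $D_\alpha$ with $\alpha\in\sigma$.

The order of vanishing $\ord_\alpha$ along $D_\alpha$, taken modulo $\ell$, defines a linear form $x_\alpha\in W^\vee$. We write $x_\sigma=(x_\alpha)_{\alpha\in\sigma}$. The divisor of a $D$-unit is linearly equivalent to zero, and therefore
\begin{equation}\label{eq:principal}
\sum_{\alpha\in I}[D_\tau D_\alpha]\,x_\alpha=0\qquad\text{for every }\tau\subseteq I\text{ with }|\tau|=n-1.
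\end{equation}

Call $\sigma\subseteq I$ a {\sl corner} if $|\sigma|=n$ and the $D_\alpha$, $\alpha\in\sigma$, have a common point. For each corner choose such a point $p_\sigma$. If $|\sigma|=n$ and $\sigma$ is not a corner, then $[D_\sigma]=0$.

Local equations of the $D_\alpha$, $\alpha\in\sigma$, form a regular system of parameters at $p_\sigma$. They define a valuation $\nu_\sigma\colon k(Y)^\times\to\Z^n$, for the lexicographic order, such that $\nu_\sigma(f)=(\ord_\alpha f)_{\alpha\in\sigma}$ for every $D$-unit $f$. For any $f\neq0,1$, either one of $\nu_\sigma(f)$, $\nu_\sigma(1-f)$ is zero or the two are equal. Hence
\[
\rho_\sigma\colon H^n\longrightarrow\F_\ell,\qquad \rho_\sigma\{f_1,\ldots,f_n\}=\det\bigl(\nu_\sigma(f_1),\ldots,\nu_\sigma(f_n)\bigr)
\]
is well defined.

\begin{defin}\label{def:omega}
The linear map $\omega\colon H^n\to S^{d_n}$ is given by
\[
\omega(h)=\sum_{\sigma\text{ corner}}[D_\sigma]\,\rho_\sigma(h)\,P(x_\sigma).
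\]
\end{defin}

\begin{prop}\label{prop:rec}
If $h=\{f_1,\ldots,f_{n-1}\}$ for $D$-units $f_j$, then $\omega(\bx h)=0$.
\end{prop}

\begin{proof}
For $\tau\subseteq I$ with $|\tau|=n-1$ put
\[
\delta_\tau=\det(\ord_\alpha f_j)_{\alpha\in\tau,\,j<n}\in\F_\ell,\qquad \lambda_\tau(z)=z\,P(x_\tau,z).
\]
The element $\rho_\sigma(\bx h)\in S$ is the determinant with rows $(x_\alpha,\ord_\alpha f_1,\ldots,\ord_\alpha f_{n-1})$, $\alpha\in\sigma$. Expand it along the first column. Since $P$ is alternating, this gives
\[
\rho_\sigma(\bx h)\,P(x_\sigma)=(-1)^{n-1}\sum_{\alpha\in\sigma}\delta_{\sigma\smallsetminus\{\alpha\}}\,\lambda_{\sigma\smallsetminus\{\alpha\}}(x_\alpha).
\]
Summing over $\sigma$, we obtain
\[
\omega(\bx h)=(-1)^{n-1}\sum_{|\tau|=n-1}\delta_\tau\sum_{\alpha\notin\tau}[D_\tau D_\alpha]\,\lambda_\tau(x_\alpha).
\]
By Fact~\ref{fact:moore}(a), the inner sum may be extended over all $\alpha\in I$, and it then equals $\lambda_\tau\bigl(\sum_\alpha[D_\tau D_\alpha]x_\alpha\bigr)$. This is zero by \eqref{eq:principal}.
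\end{proof}

\begin{rem}
The model for Definition~\ref{def:omega} is the residue formula
\[
\sum_\sigma (D_\sigma)\,\frac{\rho_\sigma(h)\rho_\sigma(h')}{\prod_{\alpha\in\sigma}x_\alpha}
\]
for the intersection number of two logarithmic forms in twisted cohomology (cf.\ \cite{Mat,MH}). As a function of $\bx$ this expression has poles. In characteristic $\ell$ one can take for $h'$ the product of the first $n$ Frobenius twists of $\bx$. Then $\rho_\sigma(h')=M(x_\sigma)$, and all poles cancel.
\end{rem}

\subsection{The value on Steinberg cycles}
\label{ss:value}
Let $t_1,\ldots,t_n$ be a transcendence basis of $k(Y)/k$. Assume that every $t_j$ defines a morphism $Y\to\PP^1_k$, that $t_j$ and $1-t_j$ are $D$-units, and that $t_j\in W$. Write
\[
E_j=t_j^*(\infty)=\sum_{\alpha\in I}b_{\alpha j}D_\alpha .
\]
Then $(E_1\cdots E_n)=[k(Y):k(t_1,\ldots,t_n)]$.

Let $0\leq r\leq n$, and let $\sigma$ be a sequence of $r$ elements of $I$. Subsets of $I$ are regarded as increasing sequences. Put
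\[
\Delta_r(\sigma)=\det(b_{\alpha j})_{\alpha\in\sigma,\,j\leq r}\in\F_\ell,\qquad u^{(r)}_\alpha=\sum_{j\leq r}b_{\alpha j}y_j\in\F_\ell[y_1,\ldots,y_n].
\]
If $\Delta_r(\sigma)\neq0$, then $u^{(s)}_\alpha\neq0$ for all $\alpha\in\sigma$ and $s\geq r$. So we may define
\[
\Phi_r=\sum_{|\sigma|=r,\ \Delta_r(\sigma)\neq0}[D_\sigma E_{r+1}\cdots E_n]\,\frac{\Delta_r(\sigma)^2}{\prod_{\alpha\in\sigma}u^{(r)}_\alpha}\ \in\ \F_\ell(y_1,\ldots,y_n).
\]
In particular $\Phi_0=[E_1\cdots E_n]$. The next lemma is a variant of the localization formulas of toric geometry.

\begin{lem}\label{lem:loc}
One has $y_r\Phi_r=\Phi_{r-1}$ for $1\leq r\leq n$.
\end{lem}

\begin{proof}
For $|\tau|=r-1$ put $g(\tau)=\Delta_{r-1}(\tau)/\prod_{\alpha\in\tau}u^{(r)}_\alpha$ if $\Delta_{r-1}(\tau)\neq0$, and $g(\tau)=0$ otherwise.

Let $|\sigma|=r$ and $\Delta_r(\sigma)\neq0$. Replacing the last column of $(b_{\alpha j})_{\alpha\in\sigma,\,j\leq r}$ by $(u^{(r)}_\alpha)_{\alpha\in\sigma}$ multiplies its determinant by $y_r$. Expansion along this column yields
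\[
y_r\,\frac{\Delta_r(\sigma)^2}{\prod_{\alpha\in\sigma}u^{(r)}_\alpha}=\sum_{\alpha\in\sigma}\Delta_r(\sigma\smallsetminus\{\alpha\},\alpha)\,g(\sigma\smallsetminus\{\alpha\}).
\]
The right side is zero when $\Delta_r(\sigma)=0$, and $\Delta_r(\tau,\alpha)=0$ when $\alpha\in\tau$. Therefore
\[
y_r\Phi_r=\sum_{|\tau|=r-1}g(\tau)\sum_{\alpha\in I}\Delta_r(\tau,\alpha)\,[D_\tau D_\alpha E_{r+1}\cdots E_n].
\]
Expansion along the last row gives $\Delta_r(\tau,\alpha)=\sum_{j\leq r}c_j(\tau)b_{\alpha j}$, where the $c_j(\tau)$ do not depend on $\alpha$ and $c_r(\tau)=\Delta_{r-1}(\tau)$. So the inner sum equals
\begin{equation}\label{eq:inner}
\sum_{j\leq r}c_j(\tau)\,[D_\tau E_jE_{r+1}\cdots E_n].
\end{equation}

Suppose that $b_{\alpha j}\neq0$ for some $\alpha\in\tau$. Then $D_\alpha$ lies in a fibre of $t_j$, so $\mathcal{O}(E_j)$ is trivial on $D_\alpha$, and the $j$-th intersection number in \eqref{eq:inner} vanishes. If $g(\tau)\neq0$, this applies to every $j<r$. Hence
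\[
y_r\Phi_r=\sum_{|\tau|=r-1}g(\tau)\,\Delta_{r-1}(\tau)\,[D_\tau E_r\cdots E_n].
\]
For the same reason, only those $\tau$ with $b_{\alpha r}=0$ for all $\alpha\in\tau$ contribute to this sum or to $\Phi_{r-1}$. For these one has $u_\alpha^{(r)}=u_\alpha^{(r-1)}$ for all $\alpha\in\tau$, so the two sums agree.
\end{proof}

\begin{prop}\label{prop:value}
One has $\omega(\beta_t)|_t=(-1)^n\,[E_1\cdots E_n]\,P(y_1,\ldots,y_n)$. If $[E_1\cdots E_n]\neq0$, then $t_1,\ldots,t_n$ are linearly independent in $V$.
\end{prop}

\begin{proof}
Let $\sigma$ be a corner, and put $A_\sigma=(\ord_\alpha t_j)_{\alpha\in\sigma,\,j\leq n}$, so that $x_\sigma|_t=A_\sigma y$.

Suppose that $t_j(p_\sigma)\neq\infty$ for some $j$. Then $b_{\alpha j}=0$ for all $\alpha\in\sigma$, so $\Delta_n(\sigma)=0$. Moreover, one of $1-t_j$ and $t_j$ is invertible at $p_\sigma$. In the first case $\rho_\sigma(\beta_t)=0$. In the second case $A_\sigma$ has a zero column, and $P(A_\sigma y)=0$ by Fact~\ref{fact:moore}(b). Thus $\sigma$ contributes neither to $\omega(\beta_t)|_t$ nor to $\Phi_n$.

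Suppose that $t_j(p_\sigma)=\infty$ for all $j$. Then $\ord_\alpha(1-t_j)=\ord_\alpha t_j=-b_{\alpha j}$ for $\alpha\in\sigma$. By Fact~\ref{fact:moore}(b), the product $\rho_\sigma(\beta_t)P(A_\sigma y)$ is zero if $\Delta_n(\sigma)=0$. Otherwise it equals
\[
(-1)^nM(y)\,\Delta_n(\sigma)^2\Big/\prod_{\alpha\in\sigma}u^{(n)}_\alpha .
\]

Altogether $\omega(\beta_t)|_t=(-1)^nM(y)\Phi_n$, and $\Phi_n=[E_1\cdots E_n]/(y_1\cdots y_n)$ by Lemma~\ref{lem:loc}. This proves the formula. If the $t_j$ are linearly dependent in $V$, then every $A_\sigma$ is singular modulo $\ell$, and so $\omega(\beta_t)|_t=0$.
\end{proof}

\section{Non-linear syzygies}
\label{sec:syz}

\subsection{Adapted transcendence bases}
\label{ss:adapted}
Let $X$ be an integral projective scheme of dimension $n\geq1$ over a field $k$, and let $\val$ be the $\ell$-adic valuation. Denote by $e(X)$ the minimum of $\val(\deg p)$ over all closed points $p$ of $X$. We call a transcendence basis $t_1,\ldots,t_n$ of $k(X)/k$ {\sl adapted} to $X$ if
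\[
\val[k(X):k(t_1,\ldots,t_n)]=e(X).
\]
For example, the affine coordinates of $\PP^n_k$ are adapted to $\PP^n_k$.

\begin{lem}\label{lem:adapted}
If $X$ is regular, or if $k$ is algebraically closed, then $X$ has an adapted transcendence basis.
\end{lem}

\begin{proof}
In both cases there is a regular closed point $p$ with $\val(\deg p)=e(X)$. Let $\pi\colon X'\to X$ be the blow-up of $p$, with exceptional divisor $E$, and let $L$ be an ample divisor on $X$. For a large multiple $m$ of $\ell$, the divisor $L'=m\pi^*L-E$ is ample, and
\[
(L'^{\,n})=m^n(L^n)-\deg p .
\]
Since $\ell^{e(X)}$ divides $(L^n)$, one has $\val(L'^{\,n})=e(X)$.

Every sufficiently large multiple of $L'$ has a section which is non-zero at finitely many prescribed closed points. So we can choose successively sections $s_0,\ldots,s_n$ of divisors $N_iL'$, with $N_i$ prime to $\ell$, such that no $s_i$ vanishes identically on an irreducible component of the common zero set of the preceding ones. These sections have no common zero. After raising them to suitable powers, we may assume that all $N_i$ are equal to one integer $N$ prime to $\ell$. They then define a finite morphism $X'\to\PP^n_k$ of degree $N^n(L'^{\,n})$. Take $t_j=s_j/s_0$.
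\end{proof}

\subsection{Cycles which are not boundaries}
\label{ss:main}
We use the following form of Gabber's theorem on alterations (cf.\ \cite[Theorem~2.1]{IT}). In dimension $2$ and in characteristic $0$, resolution of singularities can be used instead.

\begin{fact}\label{fact:gabber}
Let $X_1$ be an integral projective scheme over a field $k$ of characteristic not $\ell$, and let $Z\subsetneq X_1$ be a closed subset. There are an integral regular projective $k$-scheme $Y$ and a surjective generically finite morphism $Y\to X_1$ of degree prime to $\ell$, such that the preimage of $Z$ is the support of a strict normal crossings divisor.
\end{fact}

\begin{thm}\label{thm:main}
Let $t=(t_1,\ldots,t_n)$ be a transcendence basis adapted to $X$, and let $\K$ be an admissible algebraic extension of $k(X)$ of degree prime to $\ell$. Then, for every $s\geq0$, the cycle
\[
\bc=\bc_t(\ell-1,\ \ell^2-1,\ \ldots,\ \ell^{n-1}-1,\ \ell^n-1+s)
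\]
has non-zero class in $T^n_{d_n+s}(\K)$.
\end{thm}

\begin{proof}
Suppose that $\bc=\partial\eta$. Then this equality already holds over an admissible finite subextension $\K_1$ of $\K/k(X)$. Choose $f_1,\ldots,f_m\in\K_1^\times$, including all $t_j$ and $1-t_j$, such that $\eta$ is a sum of terms $h\otimes\gamma$, where $h$ is a symbol in the $f_i$ and $\gamma$ is a product of divided powers of the $f_i$.

By taking the closure of a graph, we find an integral projective model $X_1$ of $\K_1$ which maps to $X$ and on which every $t_j$ is a morphism to $\PP^1_k$. Let $Z\subsetneq X_1$ be a closed subset outside which all $f_i$ are invertible. Apply Fact~\ref{fact:gabber} to obtain $Y$, and let $D$ be the reduced preimage of $Z$. The equality $\bc=\partial\eta$ remains true over $k(Y)$. Let $W$ be the span of the $f_i$ in $k(Y)^\times/(k(Y)^\times)^\ell$, and put $e=e(X)$.

Closed points of $Y$ map to closed points of $X$, so their degrees are divisible by $\ell^e$. We are therefore in the situation of \S~\ref{ss:rec} and \S~\ref{ss:value}. Since $[k(Y):k(X)]$ is prime to $\ell$ and $t$ is adapted, one has $[E_1\cdots E_n]\neq0$.

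By Proposition~\ref{prop:value} the $t_j$ are linearly independent in $W$. Choose $x\in W^\vee$ with $x|_t=y_n$, and put $\omega_s=x^s\omega$. By Proposition~\ref{prop:rec} and Fact~\ref{fact:dual},
\[
\hat\omega_s(\partial\eta)=0 .
\]
On the other hand, by Proposition~\ref{prop:value}, $\hat\omega_s(\bc)$ is the coefficient of $y_1^{\ell-1}\cdots y_n^{\ell^n-1+s}$ in $(-1)^n[E_1\cdots E_n]\,y_n^sP(y)$. This coefficient is $(-1)^n[E_1\cdots E_n]\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Adjoin all but two elements of a transcendence basis to the given subfield. Then $\K_0$ is finitely generated of transcendence degree $2$ over the resulting field $k$. By \cite{Lip} it is the function field of a regular projective surface $X$ over $k$. Apply Lemma~\ref{lem:adapted} and Theorem~\ref{thm:main}, noting that $d_2=\ell^2+\ell-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
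If $\chr(k)=0$, argue in the same way: enlarge $k$ so that the transcendence degree becomes $n$, and take a regular projective model, which exists by \cite{Hir}.

If $k$ is algebraically closed, Lemma~\ref{lem:adapted} gives a transcendence basis $t_1,\ldots,t_m$ such that $[\K_0:k(t_1,\ldots,t_m)]$ is prime to $\ell$. Apply Theorem~\ref{thm:main} to the projective space of dimension $n$ over $k(t_{n+1},\ldots,t_m)$.
\end{proof}

\subsection{Sharpness for $\ell=2$}
\label{ss:sharp}
Together with Theorem~\ref{thm:one}, the next result shows that for $\ell=2$ and a function field $\K$ of a complex surface, $T^2_d(\K)\neq0$ precisely when $d\geq4$.

\begin{prop}\label{prop:sharp}
Let $\ell=2$, and let $\K$ be admissible with $H^3=0$. Then $T^2_d(\K)=0$ for $d\leq3$.
\end{prop}

\begin{proof}
We show that a linear form on $H^2\otimes\Gamma^dV$ which vanishes on boundaries is zero. Such a form assigns a linear form $\varphi_x$ on $H^2\otimes R$ to every $x\in V\otimes R$, for any commutative $\F_2$-algebra $R$. On finite-dimensional subspaces of $V$ the dependence on $x$ is polynomial and homogeneous of degree $d$. By Fact~\ref{fact:dual}, $\varphi_x(xy)=0$ for all $y\in V$.

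Let $x,y,z\in V$ with $xy=0$. Over $R=\F_2[s]$ one has $s\,\varphi_{x+sz}(zy)=\varphi_{x+sz}((x+sz)y)=0$, and hence $\varphi_x(zy)=0$.

For fixed $x$, every non-zero symbol $\{a,b\}$ can be written as such a product $zy$. Indeed, $\{x,a,b\}=0$, so $x$ is a reduced norm of the quaternion algebra $(a,b)$ (cf.\ \cite{EL}). It is thus a norm from a quadratic subfield $\K(\sqrt y)$ of this algebra. Then $xy=0$, and $\{a,b\}=zy$ for some $z$. We conclude that $\varphi_x=0$ for all $x\in V$.

The homogeneous polynomials which vanish at all $\F_2$-points lie in the ideal generated by the $x_ix_j^2+x_i^2x_j$. This settles the case $d\leq2$. For $d=3$ it gives
\[
\varphi_x=\sum_{i,j}c(v_i,v_j)\,x_ix_j^2\qquad\text{for }x=\sum_ix_iv_i,
\]
where $c\colon V\times V\to(H^2)^\vee$ is an alternating bilinear map.

Consider the multilinear form $(a,b,z,y)\mapsto c(a,b)(zy)$. It is alternating in $(a,b)$ and in $(z,y)$. The vanishing of the coefficient of $x_ix_kx_j^2$ in $\varphi_x(xy)$, for $i\neq k$, shows that it is symmetric in $(a,z)$. Hence it is alternating in all four variables. It vanishes on the degree $4$ part of $J$, so it factors through $H^4=0$. Thus $c=0$.
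\end{proof}

\begin{question}
By \cite{P2} and Theorem~\ref{thm:one}, Conjecture~\ref{conj:MK} is decided for all admissible finitely generated fields except function fields of curves over number fields. Does it hold for $\mathbb{Q}(\sqrt{-1})(t)$ and $\ell=2$?
\end{question}

\section{The Bogomolov-Positselski property and formality}
\label{sec:BP}

In this section $\K$ contains an algebraically closed field of characteristic not $\ell$. We put $G=G_\K(\ell)$ and $\LL=\sqrt[\ell^\infty]{\K}$. By Kummer theory the closed commutator subgroup $G'$ equals $G_\LL(\ell)$, and $A=G/G'$ is a free abelian pro-$\ell$ group with $H^1(A,\F_\ell)=V$.

\subsection{The spectral sequence}
\label{ss:ss}
Let $C$ be the discrete $G$-module of continuous functions $A\to\F_\ell$. Let $C_d\subseteq C$ be the annihilator of the $(d+1)$-st power of the augmentation ideal of $\F_\ell\dbl A\dbr$. Then $C=\bigcup_dC_d$ and $C_d/C_{d-1}\simeq\Gamma^dV$. By Shapiro's lemma, $H^\bullet(G,C)\simeq H^\bullet(G',\F_\ell)$.

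The filtration of $C$ yields a spectral sequence whose first page is, up to signs, the complex \eqref{eq:koszul}. From its second page on it reads
\begin{equation}\label{eq:ss}
T^n_d(\K)\ \Longrightarrow\ H^n(G',\F_\ell).
\end{equation}
In particular, if $T^2_d(\K)=0$ for all $d$, then $H^2(G',\F_\ell)=0$ and $G'$ is free.

The {\sl leading term} of a class $\theta\in H^2(G,C_d)$ is its image in $H^2\otimes\Gamma^dV$. Suppose that \eqref{eq:ss} degenerates at the second page. Then the leading term of every $\theta$ which maps to zero in $H^2(G,C)$ is a boundary of \eqref{eq:koszul}.

\subsection{Symbols which vanish over $\LL$}
\label{ss:vanish}
Fix a compatible system of primitive roots of unity $\zeta_q$, where $q$ runs through the powers of $\ell$. The next lemma rests on the familiar three-term relation in $K_2$ of a two-dimensional torus (cf.\ \cite{SV}).

\begin{lem}\label{lem:three}
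Let $U_0,U_1\in\LL^\times$ be such that $U_0^q$ and $U_1^q$ lie in $\K$ and are linearly independent in $V$. Then for every $c\in\Z/q$ one has
\[
\sum_{i,j\in\Z/q,\ i+j=c}\{1-\zeta_q^iU_0,\ 1-\zeta_q^jU_1\}=0\qquad\text{in }K_2^M(\LL)/\ell .
\]
\end{lem}

\begin{proof}
Put $U=\zeta_q^iU_0$ and $U'=\zeta_q^jU_1$. The element $R=1-UU'$ is non-zero and depends only on $c$. Apply the Steinberg relation to
\[
\frac{1-U}{R}+\frac{U(1-U')}{R}=1 .
\]
As $U$ and $-1$ are $\ell$-th powers in $\LL$, this gives $\{1-U,1-U'\}=\{1-U,R\}+\{R,1-U'\}$. Summation over $i+j=c$ yields $\{1-U_0^q,R\}+\{R,1-U_1^q\}$. This is zero, because all elements of $\K$ are $\ell$-th powers in $\LL$.
\end{proof}

The idea of combining such a relation with the extraction of roots is taken from the work of S.~Charlton, H.~Gangl, D.~Radchenko and D.~Rudenko on polylogarithms of depth two \cite{CGRR}.

\begin{prop}\label{prop:die}
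Let $u,w\in\K^\times$ be linearly independent in $V$, and let $a+b=d$. Suppose that $u$ is an $N$-th power in $\K$, where $N$ is prime to $\ell$, is invertible in $\K$, and has more than $d$ positive divisors. Then $\bc_{(u,w)}(a,b)$ is the leading term of a class $\theta\in H^2(G,C_d)$ which maps to zero in $H^2(G,C)$.
\end{prop}

\begin{proof}
Choose compatible roots $u^{1/q}$ and $w^{1/q}$. Their Kummer characters define a surjection $A\to\Z_\ell^2$. Through it we regard continuous functions on $\Z_\ell^2$ as elements of $C$. For a function $f$ which factors through $(\Z/q)^2$ put
\[
\Theta(f)=\sum_{i,j\in\Z/q}f(i,j)\,\{1-\zeta_q^iu^{1/q},\ 1-\zeta_q^jw^{1/q}\}\in K_2^M(\LL)/\ell .
\]
This does not depend on $q$, since $\prod_{\zeta^\ell=1}(1-\zeta U)=1-U^\ell$.

\smallskip
{\sl Step 1: if $m$ divides $N$, then $\Theta$ vanishes on all functions of $i+mj$.}
Write $u=u_0^m$ with $u_0\in\K$, and choose integers $r,s$ with $rm+sq=1$. The element $U_0=(u^{1/q})^ru_0^s$ satisfies $U_0^m=u^{1/q}$ and $U_0^q=u_0$. Hence
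\[
1-\zeta_q^{mi}u^{1/q}=\prod_{\varepsilon^m=1}(1-\zeta_q^i\,\varepsilon U_0).
\]
Apply Lemma~\ref{lem:three} to each pair $(\varepsilon U_0,w^{1/q})$ and add the results. This shows that $\Theta$ vanishes on the characteristic function of the set $\{(mi,j)\mid i+j=c\}\subseteq(\Z/q)^2$. These sets are the fibres of the map $(i,j)\mapsto i+mj$.

\smallskip
{\sl Step 2: $\Theta$ vanishes on all functions on $\Z_\ell^2$ which lie in $C_d$.}
The composite of $\Theta$ with a linear form is an element $\phi$ of $\F_\ell\dbl\Z_\ell^2\dbr$. This is a power series ring in two variables, hence a unique factorization domain.

By Step~1, for each divisor $m$ of $N$ the element $\phi$ lies in the kernel of the map to $\F_\ell\dbl\Z_\ell\dbr$ induced by $(i,j)\mapsto i+mj$. These kernels are principal prime ideals, and they are distinct for distinct $m$. So $\phi$ is divisible by a product of $d+1$ primes, and it lies in the $(d+1)$-st power of the augmentation ideal. This proves the claim.

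\smallskip
{\sl Step 3: construction of $\theta$.}
Let $f(i,j)=\binom ia\binom jb$. This function lies in $C_d$, and its class in $\Gamma^dV$ is $u^{(a)}w^{(b)}$. Choose $q>d$, so that $f$ factors through $B=(\Z/q)^2$. This group is the Galois group of $\K'=\K(u^{1/q},w^{1/q})$ over $\K$.

Let $C(B)$ be the module of functions $B\to\F_\ell$. By Shapiro's lemma the symbol $\{1-u^{1/q},1-w^{1/q}\}$ over $\K'$ defines a class $\alpha\in H^2(G,C(B))$. Convolution with $f$ is a homomorphism of $G$-modules
\[
\mu\colon C(B)\longrightarrow C_d,\qquad \mu(\psi)(g)=\sum_{\tau\in B}\psi(\tau)f(g-\tau).
\]
Put $\theta=\mu_*\alpha$.

Modulo $C_{d-1}$ one has $\mu(\psi)\equiv(\sum_\tau\psi(\tau))f$, and summation over $B$ induces the corestriction. By the projection formula, the corestriction of $\alpha$ is $\{1-u,1-w\}$. Hence the leading term of $\theta$ is $\bc_{(u,w)}(a,b)$.

The image of $\theta$ in $H^2(G,C)\simeq K_2^M(\LL)/\ell$ is the sum of the conjugates of the symbol, weighted by $f$. Depending on the convention in Shapiro's lemma, this is the value of $\Theta$ on $f$ or on $g\mapsto f(-g)$. Both values are zero by Step~2.
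\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}(a)]
By Lemma~\ref{lem:adapted}, $\K$ is an algebraic extension of degree prime to $\ell$ of a rational function field $k(t_1,\ldots,t_m)$, with $k$ algebraically closed and $m\geq2$. Put $k'=k(t_3,\ldots,t_m)$.

Choose $N$ prime to $\ell$, invertible in $k$, and with more than $d_2$ positive divisors. Set $u=t_1^N$ and $w=t_2$. Then $\K$ has degree prime to $\ell$ over $k'(u,w)$, and in particular $u$ and $w$ are linearly independent in $V$.

By Theorem~\ref{thm:main}, applied to $\PP^2_{k'}$, the cycle $\bc_{(u,w)}(\ell-1,\ell^2-1)$ is not a boundary. By Proposition~\ref{prop:die} it is the leading term of a class which maps to zero in $H^2(G,C)$. Hence \eqref{eq:ss} does not degenerate at the second page.
\end{proof}

\subsection{Formality}
\label{ss:formal}
A differential graded algebra is {\sl formal} if it is connected to its cohomology algebra, with zero differential, by a chain of quasi-isomorphisms. Part (b) of Theorem~\ref{thm:three} follows from part (a) and the next proposition.

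\begin{prop}\label{prop:formal}
If $C^\bullet(G_\K,\F_\ell)$ is formal, then \eqref{eq:ss} degenerates at its second page.
\end{prop}

\begin{proof}
By the Norm Residue Theorem we may replace $C^\bullet(G_\K,\F_\ell)$ by the quasi-isomorphic algebra $\mathcal{C}$ of normalized continuous cochains of $G$. This is the cobar construction of the conilpotent coalgebra $C(G)$ of continuous functions $G\to\F_\ell$. It is therefore a cofibrant differential graded algebra (cf.\ \cite[\S~9]{P4}).

If $\mathcal{C}$ is formal, there is thus a homomorphism of differential graded algebras $\mathcal{C}\to H$ which is a quasi-isomorphism. After composing with an automorphism of $H$, we may assume that it induces the identity in cohomology. Its component of degree one is a linear map $\tau\colon C(G)\to V$. This map vanishes on the constants and is the identity on $\operatorname{Hom}(G,\F_\ell)=V$.

Let $Q$ be a discrete $\F_\ell\dbl G\dbr$-module. Its normalized cochain complex is $\mathcal{C}\otimes Q$, with the differential twisted by the coaction of $C(G)$. Extension of scalars gives a map of complexes
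\[
\mathcal{C}\otimes Q\longrightarrow H\otimes Q,
\]
natural in $Q$. The differential of the target applies the coaction, then $\tau$, and then the multiplication of $H$. The map is a quasi-isomorphism for $Q=\F_\ell$. Since $G$ is a pro-$\ell$ group, it is a quasi-isomorphism for all $Q$. Hence \eqref{eq:ss} is the spectral sequence of the filtered complex $H\otimes C$.

The coaction on $C$ is the comultiplication of the subcoalgebra $C\subseteq C(G)$, which is cocommutative and conilpotent. Now $\Gamma^\bullet V$ is the cofree conilpotent cocommutative coalgebra on $V$. So $\tau|_C$ lifts to a homomorphism of filtered coalgebras $C\to\Gamma^\bullet V$. The associated graded map is an endomorphism of the graded coalgebra $\Gamma^\bullet V$ which is the identity in degree one, and it is therefore the identity.

Thus $C\to\Gamma^\bullet V$ is a filtered isomorphism which carries $\tau$ to the projection onto $V$. Up to signs, it identifies $H\otimes C$ with the complex \eqref{eq:koszul}, filtered by the degree in $\Gamma^\bullet V$. The differential of that complex lowers this degree by exactly one, so all higher differentials vanish.
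\end{proof}

\end{document}
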